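\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\renewcommand{\proofname}{{\bf Proof:}}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\SS{{\mathbb S}}
\def\HH{{\mathcal H}}
\def\NN{{\mathcal N}}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\wt{\widetilde}
\DeclareMathOperator{\Rot}{Rot}
\DeclareMathOperator{\conv}{conv}

\title[Rotation sets]{Rotation sets with a Cantor set of extreme points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct homeomorphisms of the two--torus whose rotation set has $C^1$
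boundary and a Cantor set of extreme points, and we show that such rotation
sets are dense among planar convex bodies. The proof uses, for flows, an analogue of the
duality between circuits and subsolutions of Aubry--Mather theory on graphs.
\end{abstract}

\maketitle

\section{Introduction}

Rotation vectors measure the average homological displacement of orbits. Since
the work of Poincar\'e and Schwartzman \cite{Schwartzman}, they have been a
common language for topological dynamics, the calculus of variations and
ergodic theory.

For a homeomorphism of $\T^2$ isotopic to the identity, they form the
{\it rotation set}, which Misiurewicz and Ziemian \cite{MZ} proved to be a
compact convex subset of the plane. When its interior is not empty, the
homeomorphism has infinitely many periodic orbits \cite{Franks} and positive
entropy \cite{LM}. A basic problem of the theory is to understand which convex
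sets arise in this way.\\

In this article we answer one of the long--standing questions in this
direction: {\it can a rotation set have uncountably many extreme points?}

\subsection*{Motivations and Significance}

Few shapes are known to occur. Kwapisz realized every convex polygon with
rational vertices \cite{Kwapisz1}, and later found a rotation set with
infinitely many vertices \cite{Kwapisz2}. Boyland, de Carvalho and Hall
\cite{BCH} described a one--parameter family of rotation sets, some of which
have a totally irrational extreme point. On the other side, Passeggi
\cite{Passeggi} proved that the rotation set of a generic homeomorphism is a
(possibly degenerate) rational polygon. Le Calvez and Tal \cite{LT} showed that
the boundary cannot contain a segment of irrational slope with a rational point
in its relative interior.

To the best of our knowledge, all the examples with nonempty interior found so
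far have countably many extreme points. The extreme points of a planar convex
body form a closed set, so each of these examples has an isolated extreme
point, and hence a corner.\\

The picture is different if one averages a continuous observable over a given
chaotic system. For the doubling map, Bousch \cite{Bousch} found a strictly
convex set of averages, and on shift spaces every compact convex set occurs
\cite{KW}. On the torus, however, the observable is the displacement of the map
itself. Moreover, orbits with different rotation vectors braid around each
other and force further orbits to exist. The difficulty is to keep these forced
orbits inside a prescribed convex set, at infinitely many scales at once.

\subsection*{Main contributions}

A {\it convex body} is a compact convex set with nonempty interior. A vector
$(\omega_1,\omega_2)$ is {\it totally irrational} if $1,\omega_1,\omega_2$ are
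linearly independent over $\Q$.

\begin{Theorem}\label{main}
Let $K_0\subset\R^2$ be a convex body and let $\eps>0$. There is a
homeomorphism of $\T^2$ isotopic to the identity, with a lift whose rotation
set $K$ is a convex body at Hausdorff distance less than $\eps$ from $K_0$,
such that:
\begin{itemize}
\item[{\bf (i)}] the extreme points of $K$ form a Cantor set;
\item[{\bf (ii)}] the boundary of $K$ is a curve of class $C^1$;
\item[{\bf (iii)}] all but countably many extreme points of $K$ are totally
irrational, and each extreme point is the rotation vector of an ergodic
measure.
\end{itemize}
\end{Theorem}

Our language of circuits and subsolutions comes from the Aubry--Mather theory on graphs of
Siconolfi and Sorrentino \cite{SS}. There, the irreducible minimizing measures
are carried by circuits, and the rotation vector of a circuit is its homology
class divided by its total time. Optimality is certified by a subsolution,
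whose defining inequality is an equality along the circuit.

We work with vector fields on the three--torus whose rotation set is a polygon.
To each side we attach a subsolution. To each vertex we attach an invariant
graph, made of a closed orbit and two homoclinic loops. An arbitrarily small
perturbation turns the two circuits of this graph into closed orbits, and we
write down a new subsolution that is constant on both. This cuts the vertex
off. The main point is that each of the two new closed orbits can again be
given two homoclinic loops, so that the operation can be repeated forever. All
the conditions involved are linear in the vector field. They therefore survive
gluing, and the forced orbits never have to be identified.\\

Some ingredients are classical. Our subsolutions are circle--valued Lyapunov
functions, in the tradition of \cite{Schwartzman, Fried, FKLZ}. Placing
extremal closed curves in disjoint tubes goes back to Hedlund \cite{Hedlund},
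and was used to prescribe polyhedral stable norms in \cite{BB, JTY}. The use of
a rapidly converging sequence of systems, each one simple in its own
increasingly distorted coordinates, is in the spirit of Anosov and Katok
\cite{AK}. Apart from elementary facts, the only result we use without proof is
Theorem \ref{MZthm} below.\\

We do not solve the full realization problem. The boundaries of our sets
contain segments, so the case of the disc is not decided here. We also make no
claim on the differentiability of the homeomorphisms.

\subsection{Organization of the article}

In {\bf Section \ref{prereq}} we fix the terminology and explain how
subsolutions bound rotation sets.

In {\bf Section \ref{adapted}} we introduce vector fields {\it adapted} to a
polygon, compute their rotation sets and prove that they exist.

{\bf Section \ref{split}} contains the main step, namely the splitting of a
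vertex by a small perturbation.

In {\bf Section \ref{limit}} we iterate this step and prove Theorem \ref{main}.

Finally, {\bf Appendix \ref{app}} contains a density result for the polygons
from which the iteration starts.

\section{Prerequisites on rotation sets}\label{prereq}

\subsection{Definitions and terminology}

We write $\SS:=\R/\Z$, and $|x|$ for the distance of $x\in\SS$ from $0$. Let
$\HH$ be the set of homeomorphisms of $\R^2$ that commute with the integer
translations. These are the lifts of the homeomorphisms of $\T^2$ isotopic to
the identity. The distance
\[
d(F,G):=\sup|F-G|+\sup|F^{-1}-G^{-1}|
\]
makes $\HH$ a complete metric space.

The {\it rotation set} $\Rot(F)$ of $F\in\HH$ is the set of all limits of
sequences $(F^{n_j}(z_j)-z_j)/n_j$, with $z_j\in\R^2$ and $n_j\to+\infty$. If
$\mu$ is a probability measure on $\T^2$, invariant under the map induced by
$F$, its {\it rotation vector} is $\int (F(z)-z)\,d\mu$.

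\begin{Theorem}[\cite{MZ}]\label{MZthm}
For $F\in\HH$, the set $\Rot(F)$ is compact and convex, and it coincides with
the set of rotation vectors of invariant probability measures. Each of its
extreme points is the rotation vector of an ergodic measure.
\end{Theorem}

\begin{Lemma}\label{usc}
If $F_j\to F$ in $\HH$ and $\omega\in\Rot(F_j)$ for every $j$, then
$\omega\in\Rot(F)$.
\end{Lemma}

\begin{proof}
Let $\mu_j$ be an invariant measure for $F_j$ with rotation vector $\omega$.
Any weak limit point of the $\mu_j$ is invariant for $F$ and has rotation
vector $\omega$.
\end{proof}

\subsection{Vector fields and subsolutions}

Let $M:=\T^2\times\SS$, with coordinates $(z,\tau)$. All vector fields on $M$
are smooth. Given a smooth map $\xi:M\to\SS$ and a vector or vector field $X$,
we write $X\xi$ for $d\xi(X)$, which is real valued.

We say that $X$ is {\it transversal} if $X\tau>0$. In this case, following the
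orbits of the lift of $X$ from $\R^2\times\{0\}$ to $\R^2\times\{1\}$ defines a
diffeomorphism $F_X\in\HH$. By Gronwall's inequality,
\begin{equation}\label{gronwall}
d(F_{X'},F_X)\longrightarrow 0\qquad\hbox{as $X'\to X$ uniformly.}
\end{equation}

For every smooth $\xi:M\to\SS$ there is a unique $(m,m_0)\in\Z^2\times\Z$ such
that a lift of $\xi$ has the form
\[
\wt\xi(z,\tau)=\langle m,z\rangle+m_0\,\tau+g(z,\tau),
\]
with $g$ periodic. We record this cohomology class as the affine function
\[
[\xi](\omega):=\langle m,\omega\rangle+m_0,\qquad \omega\in\R^2.
\]
Affine functions with integer coefficients will be called {\it integral}. They
form a lattice isomorphic to $\Z^3$.

A closed orbit of a transversal field $X$ has a homology class
$(h,n)\in\Z^2\times\Z$ with $n>0$. Its rotation vector $h/n$ belongs to
$\Rot(F_X)$, and the degree of $\xi$ along it is $n\,[\xi](h/n)$.

We call $\xi$ a {\it subsolution} for $X$ if $X\xi\geq0$ on $M$.

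\begin{Lemma}\label{subsol}
Let $\xi$ be a subsolution for each of the transversal fields $X_j$, and assume
that $F_{X_j}\to F$ in $\HH$. Then $[\xi]\geq0$ on $\Rot(F)$.
\end{Lemma}

\begin{proof}
We have $\wt\xi(F_{X_j}(z),1)\geq\wt\xi(z,0)$ for every $z$. In the limit this
gives
\[
[\xi]\big(F(z)-z\big)\geq g(z,0)-g(F(z),0).
\]
It remains to integrate against an invariant measure and to use Theorem
\ref{MZthm}.
\end{proof}

\subsection{Polygons}

By a {\it polygon} we mean a convex body with finitely many extreme points, all
in $\Q^2$. For each side $e$ there is a unique primitive integral function
$\ell_e$ that vanishes on $e$ and is positive in the interior. A polygon is
{\it regular} if, whenever two sides $e,e'$ meet at a vertex, the pair
$\ell_e,\ell_{e'}$ can be completed to a basis of the lattice of integral
functions.

\begin{Proposition}\label{density}
Regular polygons are dense among convex bodies in the Hausdorff distance.
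\end{Proposition}

The argument is given in Appendix \ref{app}.

\section{Vector fields adapted to a polygon}\label{adapted}

\subsection{Corners and bouquets}

A {\it profile} is a pair $(\ph,q)$, where $\ph:\SS\to[0,1)$ is smooth and
vanishes only at $0$, and $q:\R\to(0,1)$ solves $q'=\ph(q)$. In particular, $q$
is an increasing diffeomorphism onto $(0,1)$.

\begin{Definition}
A {\it corner} $(x,y,t;\ph,q)$ consists of a diffeomorphism
$(x,y,t):M\to\SS^3$ and a profile. Its {\it model field} is
\[
Z:=\ph(x)\,\partial_x+\ph(y)\,\partial_y+\partial_t .
\]
Its {\it bouquet} is the subset of $M$ given, in the coordinates $(x,y,t)$, by
\[
\G:=\{(0,0,r)\}_{r\in\R}\cup\{(q(r),0,r)\}_{r\in\R}\cup\{(0,q(r),r)\}_{r\in\R}.
\]
\end{Definition}

The bouquet is compact. It consists of a closed orbit of $Z$ and of two orbits
homoclinic to it, which we call the {\it loops}.

We shall use the following two facts.
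\begin{itemize}
\item[{\bf (F1)}] If $\G,\G'\subset\SS^3$ are countable unions of smooth
curves, then $\G\cap(\G'+c)=\emptyset$ for almost every $c\in\SS^3$. Indeed,
the set $\G-\G'$ has measure zero.
\item[{\bf (F2)}] If a compact set $\G$ is contained in an open set
$O\subset M$, there is a smooth $\chi:M\to[0,1]$, supported in $O$, such that
$\chi^{-1}(1)=\G$.
\end{itemize}

\subsection{Adapted fields}

\begin{Definition}\label{defadapted}
A transversal field $X$ is {\it adapted} to a polygon $P$ if there are a smooth
map $\xi_e:M\to\SS$ with $[\xi_e]=\ell_e$ for each side $e$, and a corner
$(x_v,y_v,t_v;\ph_v,q_v)$ for each vertex $v$, with model field $Z_v$ and
bouquet $\G_v$, such that:
\begin{itemize}
\item[{\bf (A1)}] $x_v$ and $y_v$ are obtained from the maps $\xi_e$,
$\xi_{e'}$ of the two sides at $v$ by composition with orientation preserving
diffeomorphisms of $\SS$;
\item[{\bf (A2)}] the bouquets are pairwise disjoint, and $X$ is a positive
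multiple of $Z_v$ at every point of $\G_v$;
\item[{\bf (A3)}] for each side $e$, with endpoints $v$ and $v'$,
\[
X\xi_e\geq0,
\]
and the inequality is strict outside $\G_v\cup\G_{v'}$;
\item[{\bf (A4)}] for each vertex $v$,
\[
Xx_v+Xy_v\geq\max\{\ph_v(x_v),\ph_v(y_v)\}\,Xt_v,
\]
and the inequality is strict outside $\G_v$.
\end{itemize}
\end{Definition}

\begin{Remark}\label{linear}
Condition (A3) confines the rotation set to $P$. Condition (A4) is an equality
on $\G_v$. Roughly speaking, it says that no orbit moves in the coordinates
$x_v,y_v$ more slowly than the loops do.

At each point of $M$, the inequalities in (A3) and (A4) are linear and
homogeneous in the vector $X$. Hence they are preserved by positive rescalings
and by convex combinations. A convex combination satisfies one of them strictly
as soon as one of its terms with positive weight does.
\end{Remark}

\begin{Proposition}\label{rotP}
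If $X$ is adapted to $P$, then $\Rot(F_X)=P$. In addition, $[t_v](v)>0$ for
every vertex $v$.
\end{Proposition}

\begin{proof}
Lemma \ref{subsol} and (A3) give $\Rot(F_X)\subset P$. By (A2), the circle
$\{x_v=y_v=0\}$ is a closed orbit of $X$, along which $x_v$, $y_v$, $t_v$ have
degrees $0$, $0$, $1$. Thus $[x_v]$ and $[y_v]$ vanish at its rotation vector,
and $[t_v]$ is positive there. By (A1), this rotation vector is $v$. The
convexity of $\Rot(F_X)$ concludes the proof.
\end{proof}

\begin{Proposition}\label{start}
Every regular polygon admits an adapted field.
\end{Proposition}

\begin{proof}
For each side $e$, let $\xi_e:M\to\SS$ be the group homomorphism of class
$\ell_e$. Given a vertex $v$ with sides $e,e'$, complete $\ell_e,\ell_{e'}$ to
a basis by an integral function $\ell$. Then $\ell(v)\neq0$, and we may assume
$\ell(v)>0$. Let $(x_v,y_v,t_v)$ be the automorphism of $M$ with classes
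$\ell_e,\ell_{e'},\ell$, composed with a translation to be chosen. Then (A1)
holds, and $\partial_{t_v}$ is a constant field, equal to a positive multiple
of $(v,1)$.

Fix a point $\omega_*$ in the interior of $P$, and let $X_*$ be the constant
field $(\omega_*,1)$. We use the same profile $(\ph,q)$ at all vertices. If
$\max\ph$ is small enough, then, whatever the translations are:
\begin{itemize}
\item[--] $X_*$ satisfies all the inequalities (A3), (A4) strictly;
\item[--] $Z_v$ is transversal, and it satisfies strictly (A3) for the sides
not containing $v$ and (A4) for the vertices other than $v$.
\end{itemize}
Indeed, these statements hold when $\ph$ is replaced by $0$. The three
remaining inequalities hold for $Z_v$, in the weak sense, by its definition.

By (F1), we can choose the translations so that the bouquets are pairwise
disjoint. By (F2), we can take functions $\chi_v$ with disjoint supports and
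$\chi_v^{-1}(1)=\G_v$. In view of Remark \ref{linear}, the field
\[
X:=\Big(1-\sum_v\chi_v\Big)X_*+\sum_v\chi_vZ_v
\]
is adapted to $P$.
\end{proof}

\section{Splitting a vertex}\label{split}

This section is devoted to the following result.

\begin{Theorem}\label{splitting}
Let $X$ be adapted to $P$, let $v$ be a vertex of $P$ with exterior angle
$\theta$, and let $\eps>0$. There are a polygon $P'$ and a field $X'$ adapted
to $P'$ such that:
\begin{itemize}
\item[{\bf (i)}] $P'$ is obtained from $P$ by cutting off a triangle at $v$ of
diameter less than $\eps$, so that $v$ is replaced by two vertices and the
other vertices are unchanged;
\item[{\bf (ii)}] the exterior angles at the two new vertices are less than
$2\theta/3$;
\item[{\bf (iii)}] $\sup|X'-X|<\eps$;
\item[{\bf (iv)}] each side of $P'$ contained in a side $e$ of $P$ is given the
same map $\xi_e$.
\end{itemize}
\end{Theorem}

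We drop the index $v$ and write $(x,y,t;\ph,q)$, $Z$, $\G$. We denote by $e_1$,
$e_2$ the sides corresponding to $x$, $y$, and by $v_1$, $v_2$ their endpoints
other than $v$. We set $T:=q^{-1}:(0,1)\to\R$. Then $T'=1/\ph$, and the two
loops are
\[
\{y=0,\ t=T(x)\}\qquad\hbox{and}\qquad\{x=0,\ t=T(y)\}.
\]

\begin{Remark}\label{graph}
The construction is best read on a graph. Think of $\G$ as a graph with one
vertex, the closed orbit, and two edges, the loops. Waiting at the vertex and
then running along an edge gives two circuits. The degrees of $(x,y,t)$ along
them are $(1,0,n_1)$ and $(0,1,n_2)$, where $n_1,n_2$ are large. The class
$n_1[x]+n_2[y]-[t]$ vanishes on both, as the intrinsic length vanishes on the
optimal circuits in \cite{SS}. We are going to realize the two circuits as
closed orbits, and this class as a subsolution.
\end{Remark}

\subsection{A first perturbation}

We call {\it remote} the inequalities (A3) for the sides not containing $v$,
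and the inequalities (A4) for the vertices other than $v$.

Let $\NN$ be an open neighborhood of $\G$ such that $Xt>0$ on $\NN$ and
$\overline\NN$ does not meet the other bouquets. The remote inequalities are
strict for $X$ on $\overline\NN$. After decreasing $\eps$, we can therefore
assume that:
\begin{equation}\label{remote}
\parbox{0.82\textwidth}{if $p\in\NN$ and $W\in T_pM$ satisfies
$|W-X(p)|<\eps$, then $W$ is transversal and satisfies the remote inequalities
strictly.}
\end{equation}

We say that $W\in T_pM$ is {\it good} if $p\in\NN$, $Wt>0$, and the rescaled
vector
\[
\widehat W:=\frac{Xt(p)}{Wt}\,W
\]
satisfies $|\widehat W-X(p)|<\eps$. Good vectors form an open subset of $TM$.
By (A2), this set contains $Z(p)$ for every $p\in\G$. Since $\G$ is compact,
there is $\kappa>0$ with the following property. A vector $W$ at $(x,y,t)$,
with $Wt>0$, is good provided that for some $(x_0,y_0,t_0)\in\G$
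\begin{equation}\label{good}
|x-x_0|,\ \ |y-y_0|,\ \ |t-t_0|,\ \
\Big|\frac{Wx}{Wt}-\ph(x_0)\Big|,\ \
\Big|\frac{Wy}{Wt}-\ph(y_0)\Big|\ <\ \kappa .
\end{equation}

Now let $\chi_0\geq0$ be a smooth function supported in $\NN$ and positive on
$\G$. We set
\[
X_1:=X+\chi_0\,(\partial_x+\partial_y),
\]
and we take $\chi_0$ so small that $\sup|X_1-X|<\eps$. By (A3) and (A4),
\begin{equation}\label{X1a}
\begin{array}{l}
X_1x\geq0,\quad\hbox{strictly outside $\G_{v_1}$},\\[2pt]
X_1y\geq0,\quad\hbox{strictly outside $\G_{v_2}$},
\end{array}
\end{equation}
and
\begin{equation}\label{X1b}
X_1x+X_1y>\max\{\ph(x),\ph(y)\}\,X_1t\qquad\hbox{on the whole of $M$.}
\end{equation}

\subsection{The new subsolution}

Given $\delta\in(0,1/4)$, we set
\[
J:=(-\delta,\delta)\subset\SS,\qquad \lambda:=\max_{\overline J}\ph .
\]
There is a smooth map $h:\SS\to\SS$, with $h'>0$, such that $\psi:=1/h'$
satisfies
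\begin{equation}\label{defh}
h(0)=0,\qquad h=T \bmod 1\ \hbox{ outside $J$},\qquad
\psi\leq2\lambda\ \hbox{ on $J$}.
\end{equation}
To obtain it, add to $\ph$ a non-negative bump supported in $J$, positive at
$0$ and bounded by $\lambda$, and take the reciprocal. Then add non-negative
bumps supported in $(0,\delta)$ and in $(-\delta,0)$, so that the integrals of
the resulting function over these two intervals are $T(\delta)$ and
$-T(1-\delta)$ modulo $1$. The integral over $\SS$ is then an integer, and the
primitive vanishing at $0$ is the required map $h$.

We have $\psi=\ph$ outside $J$, so that $|\psi-\ph|\leq2\lambda$ everywhere.
Moreover $\lambda\to0$ as $\delta\to0$. By \eqref{X1b} and compactness, we can
fix $\delta$ so small that
\begin{equation}\label{delta}
\delta<\kappa,\qquad 2\lambda<\kappa,
\end{equation}
and
\begin{equation}\label{X1c}
X_1x+X_1y>\max\{\psi(x),\psi(y)\}\,X_1t\qquad\hbox{on $M$.}
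\end{equation}

For $s>0$, let $\Theta_s$ be the diffeomorphism of $\SS$ defined by
$\tan\pi\Theta_s(x)=s^{-1}\tan\pi x$. We have
\[
\Theta_s'(x)=\frac{s}{s^2\cos^2\pi x+\sin^2\pi x},\qquad
\Theta_s^{-1}=\Theta_{1/s}.
\]
Therefore, as $s\to0$:
\begin{equation}\label{theta}
\begin{array}{ll}
\Theta_s\to\frac12,\quad \Theta_s'\to0
 &\hbox{uniformly outside $J$},\\[3pt]
\Theta_s^{-1}\to0,\quad (\Theta_s^{-1})'\to0
 &\hbox{uniformly on $[-\frac14,\frac14]$}.
\end{array}
\end{equation}
Given even integers $k_1,k_2\geq2$, we define
\begin{equation}\label{newcoord}
\begin{array}{c}
u:=\Theta_s(x),\qquad w:=\Theta_s(y),\\[3pt]
\zeta:=h(x)+h(y)+k_1u+k_2w-t.
\end{array}
\end{equation}
The map $(u,w,\zeta):M\to\SS^3$ is a diffeomorphism, since $x$, $y$ and then
$t$ can be recovered smoothly from it. In particular $[\zeta]$ is primitive. It
does not depend on $s$, and it is given by
\[
[\zeta]=n_1[x]+n_2[y]-[t],\qquad n_i:=k_i+\deg h.
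\]

We set $P':=P\cap\{[\zeta]\geq0\}$. By Proposition \ref{rotP}, we have
$[\zeta](v)=-[t](v)<0$. The functions $[x]$ and $[y]$ are non-negative on $P$,
and $v$ is their only common zero. Hence, when $k_1$ and $k_2$ are large, $P'$
is obtained by cutting off a small triangle at $v$. By choosing the ratio
$k_1/k_2$, we can also make the gradient of $[\zeta]$ as close in direction as
we wish to the bisector of the gradients of $[x]$ and $[y]$.

We fix $k_1,k_2$ so that items (i) and (ii) of Theorem \ref{splitting} hold,
and we denote by $a\in e_2$ and $b\in e_1$ the two new vertices. The new side
$[a,b]$ is given the map $\zeta$.

\begin{Lemma}\label{background}
For every $s>0$ we have
\[
X_1\zeta>X_1u+X_1w,\qquad X_1u\geq0,\qquad X_1w\geq0\qquad\hbox{on $M$.}
\]
\end{Lemma}

\begin{proof}
The last two inequalities follow from \eqref{X1a}. From \eqref{X1a} and
\eqref{X1c} we get
\[
\frac{X_1x}{\psi(x)}+\frac{X_1y}{\psi(y)}-X_1t\ \geq\
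\frac{X_1x+X_1y}{\max\{\psi(x),\psi(y)\}}-X_1t\ >\ 0.
\]
By \eqref{newcoord}, it follows that $X_1\zeta>k_1X_1u+k_2X_1w$.
\end{proof}

\subsection{The new bouquets}

Fix $\beta\in(0,1/8)$ such that
\begin{equation}\label{beta}
2(k_1+k_2)\,\beta<\kappa .
\end{equation}
Let $(\wt\ph,\wt q)$ be a profile with $\wt\ph\geq1-\beta$ outside
$(-\beta,\beta)$ and $\wt q(1)=\frac12$. The function $\wt q$ is increasing,
its derivative is less than $1$, and the derivative is at least $1-\beta$ as
long as $\wt q\in[\beta,1-\beta]$. Consequently
\begin{equation}\label{ramp}
\Big|\,\wt q(r)-\min\big\{1,\max\{0,r-\tfrac12\}\big\}\Big|\leq\beta
\qquad\hbox{for every $r\in\R$.}
\end{equation}
We attach to $a$ and $b$ the corners
\[
(\zeta,w,u;\wt\ph,\wt q)\qquad\hbox{and}\qquad(\zeta,u,w;\wt\ph,\wt q),
\]
with bouquets $\G_a$, $\G_b$ and model fields $Z_a$, $Z_b$. In particular,
\begin{equation}\label{Za}
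Z_au=1,\qquad Z_aw=\wt\ph(w),\qquad Z_a\zeta=\wt\ph(\zeta),
\end{equation}
and $Z_b$ is described by exchanging $u$ and $w$.

The next result is the heart of the construction. It says that the new
bouquets, loops included, run close to the old one and in nearly the same
direction.

\begin{Proposition}\label{close}
If $s$ is small enough, then $Z_a$ is good at every point of $\G_a$, and $Z_b$
is good at every point of $\G_b$.
\end{Proposition}

\begin{proof}
The two statements correspond to each other when $(x,u,k_1)$ and $(y,w,k_2)$
are exchanged, so we only consider $Y:=Z_a$.

In the coordinates $(\zeta,w,u)$, the points of $\G_a$ are $(0,0,r)$,
$(\wt q(r),0,r)$ and $(0,\wt q(r),r)$. From \eqref{ramp} we deduce that, on
$\G_a$,
\begin{align}
|u-\tfrac12|\leq\beta\quad&\Longrightarrow\quad
 |w|\leq2\beta\ \hbox{ and }\ |\zeta|\leq2\beta,\label{wall1}\\
|w-\tfrac12|\leq\beta\quad&\Longrightarrow\quad
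 |u|\leq2\beta\ \hbox{ and }\ \zeta=0.\label{wall2}
\end{align}
Indeed, in the first case $r-\frac12$ is within $\beta$ of an integer, so
$\wt q(r)$ is within $2\beta$ of $0$ or $1$. In the second case the point has
the form $(0,\wt q(r),r)$, and $|r-1|\leq2\beta$.

By \eqref{newcoord} and \eqref{Za},
\begin{equation}\label{Yxy}
Yx=\frac1{\Theta_s'(x)}>0,\qquad Yy=\frac{\wt\ph(w)}{\Theta_s'(y)}\geq0,
\end{equation}
and
\begin{equation}\label{Yt}
Yt=\frac{Yx}{\psi(x)}+\frac{Yy}{\psi(y)}+R,\qquad
R:=k_1+k_2\,\wt\ph(w)-\wt\ph(\zeta).
\end{equation}
Note that $1\leq R\leq k_1+k_2$, so $Yt>0$. We check \eqref{good} at a point of
$\G_a$, distinguishing three cases. All the limits below are taken as $s\to0$
and are uniform in the point. Recall that $h$, $\psi$, $k_1$, $k_2$ and $\beta$
do not depend on $s$.

\smallskip
{\it Case 1: $x\in J$ and $y\in J$.} By \eqref{defh}, \eqref{Yxy} and
\eqref{Yt},
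\[
0\leq\frac{Yx}{Yt}\leq\psi(x)\leq2\lambda,\qquad
0\leq\frac{Yy}{Yt}\leq\psi(y)\leq2\lambda .
\]
In view of \eqref{delta}, condition \eqref{good} holds with
$(x_0,y_0,t_0)=(0,0,t)$.

\smallskip
{\it Case 2: $x\notin J$.} By \eqref{theta}, $u\to\frac12$ and $Yx\to+\infty$.
For small $s$ we can therefore apply \eqref{wall1}, which gives
$|w|\leq2\beta<\frac14$. Using \eqref{theta} again, we obtain
\[
y=\Theta_s^{-1}(w)\to0,\qquad Yy=\wt\ph(w)\,(\Theta_s^{-1})'(w)\to0.
\]
Since $\psi(x)=\ph(x)$, we deduce from \eqref{Yt} that
\[
\frac{Yx}{Yt}-\ph(x)\to0,\qquad \frac{Yy}{Yt}\to0.
\]
Moreover $h(x)=T(x)$ in $\SS$ and $k_1$ is even, so \eqref{newcoord} gives
\[
t-T(x)=h(y)+k_1\big(u-\tfrac12\big)+k_2w-\zeta\qquad\hbox{in $\SS$.}
\]
The first two terms tend to $0$. By \eqref{wall1}, the other two contribute at
most $2(k_2+1)\beta$, which is less than $\kappa$ by \eqref{beta}. Hence, for
small $s$, condition \eqref{good} holds with $(x_0,y_0,t_0)=(x,0,T(x))$.

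\smallskip
{\it Case 3: $y\notin J$.} Now $w\to\frac12$. For small $s$ we have
$\wt\ph(w)\geq1-\beta$, so that $Yy\to+\infty$. By \eqref{wall2}, we also have
$|u|\leq2\beta$ and $\zeta=0$. As before, $x\to0$ and $Yx\to0$, and therefore
\[
\frac{Yx}{Yt}\to0,\qquad \frac{Yy}{Yt}-\ph(y)\to0.
\]
Since $k_2$ is even,
\[
t-T(y)=h(x)+k_2\big(w-\tfrac12\big)+k_1u\qquad\hbox{in $\SS$.}
\]
The first two terms tend to $0$, and the last one is at most
$2k_1\beta<\kappa$. Hence, for small $s$, condition \eqref{good} holds with
$(x_0,y_0,t_0)=(0,y,T(y))$.
\end{proof}

We fix $s$ as in Proposition \ref{close}. The sets $\G_a$ and $\G_b$ may
intersect. To separate them, we replace the corner at $b$ by
\[
(\zeta-c_1,\,u-c_2,\,w-c_3;\ \wt\ph,\wt q),
\]
where $c\in\SS^3$ is small, and we keep the notation $\G_b$, $Z_b$. By (F1), we
can choose $c$ so that $\G_a\cap\G_b=\emptyset$. Since $\G_b$ is compact and
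goodness is an open condition, $Z_b$ is still good on $\G_b$.

\subsection{Gluing}

\begin{proof}[{\bf Proof of Theorem \ref{splitting}:}]
We keep the maps $\xi_e$ of the old sides and the corners of the old vertices
other than $v$. Together with $\zeta$ and the corners at $a$ and $b$, they
satisfy (A1) for $P'$, because $u$ and $w$ are reparametrizations of $x$ and
$y$.

Choose disjoint open neighborhoods of $\G_a$ and $\G_b$ on which $Z_a$ and
$Z_b$, respectively, are good. They are contained in $\NN$. Let $\chi_a$,
$\chi_b$ be given by (F2) for these neighborhoods, and set
\[
X':=(1-\chi_a-\chi_b)\,X_1+\chi_a\widehat Z_a+\chi_b\widehat Z_b .
\]
Then $\sup|X'-X|<\eps$, and $X'=X$ outside $\NN$. In particular, (A2) holds. By
\eqref{remote}, the field $X'$ is transversal, and it satisfies the remote
inequalities with the required strictness.

Five inequalities remain. For a vector $W$, condition (A3) for the sides
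$[v_1,b]$, $[v_2,a]$ and $[a,b]$ is equivalent to
\begin{equation}\label{three}
Wu\geq0,\qquad Ww\geq0,\qquad W\zeta\geq0,
\end{equation}
respectively. Condition (A4) at $a$ and at $b$ reads
\begin{align}
W\zeta+Ww&\geq\max\{\wt\ph(\zeta),\wt\ph(w)\}\,Wu,\label{A4a}\\
W\zeta+Wu&\geq\max\{\wt\ph(\zeta-c_1),\wt\ph(u-c_2)\}\,Ww.\label{A4b}
\end{align}
We check them for each of the three fields being glued, recalling that
$0\leq\wt\ph<1$.
\begin{itemize}
\item[--] By Lemma \ref{background}, the field $X_1$ satisfies all five. The
last three are strict everywhere. By \eqref{X1a}, the first is strict outside
$\G_{v_1}$ and the second is strict outside $\G_{v_2}$.
\item[--] By \eqref{Za}, the field $Z_a$ satisfies \eqref{three} and
\eqref{A4a}, with $Z_au>0$. It satisfies \eqref{A4b} strictly, because the left
hand side is at least $1$ and the right hand side is less than $1$.
\item[--] In the same way, $Z_b$ satisfies \eqref{three} and \eqref{A4b}, with
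$Z_bw>0$, and it satisfies \eqref{A4a} strictly.
\end{itemize}
By Remark \ref{linear}, all five inequalities hold for $X'$. Outside
$\G_a\cup\G_b$ the weight of $X_1$ is positive, so they are strict wherever
they are strict for $X_1$. On $\G_a$ we have $X'=\widehat Z_a$, so $X'u>0$ and
\eqref{A4b} is strict. On $\G_b$ we have $X'=\widehat Z_b$, so $X'w>0$ and
\eqref{A4a} is strict. This is exactly the strictness required by (A3) and
(A4). Hence $X'$ is adapted to $P'$, and items (i)--(iv) hold.
\end{proof}

\section{The limit homeomorphism}\label{limit}

\subsection{The iteration}

Let $K_0$ and $\eps$ be as in Theorem \ref{main}. By Propositions \ref{density}
and \ref{start}, there are a polygon $P_0$, at distance less than $\eps/2$ from
$K_0$, and a field adapted to it.

Suppose that a polygon $P_k$ and an adapted field have been constructed. We
choose $r_k>0$, and for each vertex $v$ of $P_k$ we denote by $B_v$ the closed
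disc of center $v$ and radius $2r_k$. We take $r_k$ so small that:
\begin{itemize}
\item[{\bf (R1)}] $r_0<\eps/4$, and $r_k\leq r_{k-1}/2$ if $k\geq1$;
\item[{\bf (R2)}] each disc $B_v$ is strictly separated by a line from the
union of the discs of the other vertices of $P_k$.
\end{itemize}
We then apply Theorem \ref{splitting} once to each vertex of $P_k$, one after
the other, cutting off triangles of diameter less than $r_k$. We call $P_{k+1}$
the resulting polygon.

Let $X^{(j)}$ be the field obtained after a total of $j$ splittings, and set
$F_j:=F_{X^{(j)}}$. By \eqref{gronwall} and Theorem \ref{splitting} (iii), we
can perform each splitting so that
\[
d(F_{j+1},F_j)<2^{-j}.
\]
Then $F_j$ converges to some $F\in\HH$. We set $K:=\bigcap_kP_k$.

\begin{Proposition}\label{rotK}
$\Rot(F)=K$.
\end{Proposition}

\begin{proof}
Let $e$ be a side of some $P_k$. By Theorem \ref{splitting} (iv), the map
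$\xi_e$ is a subsolution for $X^{(j)}$ for all large $j$. Lemma \ref{subsol}
gives $\ell_e\geq0$ on $\Rot(F)$. Hence $\Rot(F)\subset K$. Conversely,
$K\subset\Rot(F_j)$ for every $j$ by Proposition \ref{rotP}, so
$K\subset\Rot(F)$ by Lemma \ref{usc}.
\end{proof}

\subsection{The shape of the rotation set}

\begin{proof}[{\bf Proof of Theorem \ref{main}:}]
By (R1), the disc of a vertex of $P_k$ contains the discs of the two vertices
of $P_{k+1}$ that replace it. By (R2), the discs of one generation are pairwise
disjoint. Their radii tend to $0$, so
\[
C:=\bigcap_{k\geq0}\ \bigcup_{v\ {\rm vertex\ of}\ P_k}B_v
\]
is a Cantor set. The set of vertices of $P_k$ is at Hausdorff distance at most
$2r_k$ from $C$. It follows that $K=\conv C$, and that the distance between $K$
and $K_0$ is less than $\eps$. By (R2), $C$ is not contained in a line: among
three collinear points chosen in distinct discs of the first generation, the
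middle one could not be separated from the other two. Thus $K$ is a convex
body.

\smallskip
{\bf (i)} Every extreme point of $K=\conv C$ belongs to $C$. Conversely, assume
that $\omega\in C$ is not extreme. Then it is a convex combination of finitely
many extreme points $\omega_1,\dots,\omega_n\in C\setminus\{\omega\}$. For $k$
large, the disc of generation $k$ containing $\omega$ contains none of the
$\omega_i$. By (R2), a line separates $\omega$ strictly from all the
$\omega_i$, which is impossible. Hence the set of extreme points is $C$.

\smallskip
{\bf (ii)} Let $e=[v,v']$ be a side of $P_k$. Every later polygon has a side
contained in $e$, with one endpoint in $B_v$ and the other in $B_{v'}$. These
discs are disjoint, so $e\cap K$ is a nondegenerate segment. Thus the outer
unit normal of $e$ defines a supporting line of $K$ that touches $K$ at more
than one point.

By Theorem \ref{splitting} (ii), the exterior angles of $P_k$ are at most
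$(2/3)^k\pi$. The normals of the sides of all the $P_k$ are therefore dense in
the unit circle.

Suppose that $K$ had two distinct outer unit normals at a boundary point
$\omega$. Every direction strictly between them would then define a supporting
line touching $K$ only at $\omega$. This contradicts the density just proved.
So $K$ has a unique supporting line at each boundary point, which for a convex
body means that the boundary is of class $C^1$.

\smallskip
{\bf (iii)} A vector that is not totally irrational lies on one of the
countably many lines $\{\ell=0\}$, with $\ell$ integral and nonconstant. Each
line contains at most two extreme points of $K$. This proves the first
assertion. The second follows from Proposition \ref{rotK} and Theorem
\ref{MZthm}.
\end{proof}

\begin{Remark}
The triangle removed in Theorem \ref{splitting} has to be small in terms of the
field already constructed, and a part of every side survives in the limit. This
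is why the present argument does not produce strictly convex rotation sets.
\end{Remark}

\appendix

\section{Proof of Proposition \ref{density}}\label{app}

Polygons with rational vertices are dense among convex bodies. It is therefore
enough to show that a vertex $v$ of a polygon $P$ can be cut off, by removing
an arbitrarily small triangle, in such a way that the regularity condition
holds at the two new vertices.

Let $\ell_1,\ell_2$ be the primitive integral functions of the sides at $v$,
and let $\Lambda$ be the lattice of integral functions vanishing at $v$.
Evaluation at $v$ maps the integral functions onto an infinite cyclic subgroup
of $\Q$, with kernel $\Lambda$. Hence there is an integral function $\ell_0$,
with $\ell_0(v)>0$, such that the whole lattice is $\Lambda\oplus\Z\ell_0$. We
set
\[
\ell:=n(\ell_1+\ell_2)-\ell_0 .
\]
For a large integer $n$, the polygon $P\cap\{\ell\geq0\}$ is obtained from $P$
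by cutting off a small triangle at $v$.

For $i=1,2$, the function $\ell_i$ is primitive, so it belongs to a basis
$\ell_i,\ell_i'$ of $\Lambda$. Since $\ell\equiv-\ell_0$ modulo $\Lambda$, the
three functions $\ell_i,\ell_i',\ell$ form a basis of the whole lattice. Thus
$\ell$ is primitive, and the regularity condition holds at both new vertices.
Performing this operation at every vertex of $P$ proves the proposition.\qed

\end{document}
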